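\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\vac}{\mathbf 1}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ddim}{\operatorname{ddim}}
\newcommand{\E}{\mathcal E}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\tU}{\widetilde U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof. }}

\title{{\bf Strong finite generation of self-dual vertex algebras with a free field realization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} Let $W$ be a vertex algebra which is freely generated by finitely many even fields, such as a Heisenberg or $\beta\gamma$ algebra, a universal affine algebra or a universal $W$-algebra. Reductive orbifolds and affine cosets of these algebras have been shown to be strongly finitely generated by means of classical invariant theory, at generic values of the level. We prove that every self-dual vertex algebra of CFT type which embeds in $W$ is strongly finitely generated. The same holds for self-dual, lattice graded subalgebras of the tensor product of $W$ with a lattice vertex algebra.

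\section{Introduction}

A vertex algebra is strongly finitely generated if it is spanned by the normally ordered products of the derivatives of finitely many fields. The Hilbert problem for vertex algebras asks when this property passes to subalgebras, in particular to orbifolds and cosets; see [L1] and [CL1]. We show that, when the larger algebra is freely generated by even fields, the property passes to all self-dual subalgebras of CFT type, however they are defined. For instance, a simple vertex operator algebra $U$ of CFT type with $L(1)U_1=0$ is strongly finitely generated as soon as it can be embedded in a tensor product of finitely many Heisenberg and $\beta\gamma$ algebras.

The classical limit of an orbifold or coset usually needs infinitely many generators. It was observed in [BFH] and [BEHHH] that quantum corrections make almost all of them redundant in examples. Linshaw proved strong finite generation for reductive orbifolds of Heisenberg algebras, of $\beta\gamma$ algebras under subgroups of the general linear group, and of affine algebras at generic level [L1], [L2]. Creutzig and Linshaw proved it for large families of affine cosets, and for orbifolds and affine cosets of $W$-algebras, again at generic level [CL1], [CL2]. Their method is to degenerate the subalgebra to an orbifold of free fields and to use Weyl's fundamental theorems. It requires a group, and it does not identify the exceptional levels.

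Our main result, Theorem \ref{t3.1}, requires neither a group nor a deformation. It covers simple cosets at every level and simple commutants of subalgebras which are not affine. It also allows exponential fields, and so covers the kernels of screening operators on lattice vertex algebras whenever they are self-dual of CFT type. Dong, Gao, Ren and Zhu [DGRZ] recently proved that rationality implies $C_2$-cofiniteness for simple, strongly finitely generated vertex operator algebras of CFT type, and asked whether strong finite generation is automatic. For the algebras treated here it is. We do not solve the Hilbert problem inside an arbitrary strongly finitely generated algebra; see Remark \ref{r3.8}.

Section 2 contains a chain condition for the modes of a filtered vertex algebra. It holds because, once the creation operators are inverted, the symbols of the annihilation operators generate a Noetherian ring. In Section 3 we show that the vectors dual to an infinite minimal set of strong generators would violate this condition. The use of an ascending chain is modeled on Hilbert's proof of the finiteness theorem for invariants. The filtrations are those of Li [Li3], [Li4], and the study of $U/C_2(U)$ through vectors of bounded pole order in the dual space goes back to [Li2].

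For the basic identities of vertex algebras, invariant bilinear forms and lattice vertex algebras, the reader may consult [FHL] and [K].

\section{Vertex algebras with a degree function}

We work over $\CC$. In this section all vertex algebras are purely even. Here is our standing notation.

\medskip
\begin{tabular}{ll}
$a_n$ & The coefficient of $z^{-n-1}$ in $Y(a,z)$.\\
$T$ & The translation operator, $Ta=a_{-2}\vac$.\\
$D^{(k)}$ & The divided power $D^k/k!$ of an operator $D$.\\
$C_2(U)$ & The span of the vectors $a_{-n}b$ with $a,b\in U$ and $n\ge2$.\\
$\ddim A$ & The differential dimension of a differential domain $A$.
\end{tabular}
\medskip

A differential domain is a commutative integral domain $A$ over $\CC$ with a derivation $\partial$. Elements $s_1,\dots,s_r$ of $A$ are {\it differentially independent} if the $\partial^ks_i$, for $k\ge0$ and $1\le i\le r$, are algebraically independent. The supremum of such $r$ is $\ddim A$; compare [Ko]. It does not increase on passing to a differential subalgebra.

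If $A$ is generated by $m$ elements and their derivatives, then $\ddim A\le m$. Indeed, given $m+1$ elements of $A$, there is a constant $c$ such that their derivatives of order less than $N$ lie in a subalgebra with $m(N+c)$ generators, and $m(N+c)<(m+1)N$ for large $N$.

A {\it degree function} on a nonzero vertex algebra $U$ assigns an integer $\deg a$ to each nonzero $a\in U$. We put $\deg0=-\infty$. We require that each set $G_e=\{a\mid \deg a\le e\}$ be a subspace and that, for nonzero $a$ and $b$,
\begin{equation}\label{deg}
\begin{gathered}
\deg(a_{-1}b)=\deg a+\deg b,\qquad \deg Ta\le\deg a,\\
\deg(a_nb)<\deg a+\deg b\quad\text{for } n\ge0.
\end{gathered}
\end{equation}
Then $\deg\vac=0$. Since $a_{-k-1}=(T^{(k)}a)_{-1}$, we have $\deg(a_nb)\le\deg a+\deg b$ for all $n$. The commutator and the associator of the product $a_{-1}b$ are sums of terms which involve a nonnegative mode. Hence this product and $T$ make $\gr U=\bigoplus_eG_e/G_{e-1}$ a differential domain [Li3]. A degree function restricts to any vertex subalgebra $U'$, and $\gr U'$ is a differential subalgebra of $\gr U$.

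Call a subset $\Sigma$ of $U$ {\it uniformly local} if for every $a\in U$ there is an integer $K(a)$ such that $a_n\phi=0$ for all $n\ge K(a)$ and all $\phi\in\Sigma$. Section 3 depends on the following chain condition.

\begin{thm}\label{t2.1}
Let $U$ be a vertex algebra with a degree function such that $\ddim\gr U$ is finite. Let $\Sigma\subset U$ be uniformly local, and let $x_1,x_2,\dots$ be modes of vectors of $U$. Then there is an integer $m$ such that every $\phi\in\Sigma$ which is annihilated by $x_1,\dots,x_m$ is annihilated by all the $x_i$.
\end{thm}

We shall attach to $\Sigma$ a commutative graded ring $S$ and prove that a localization of $S$ is Noetherian. The operators $x_i$ then give an ascending chain of ideals.

Let $t$ be an indeterminate, extend the vertex operations linearly to $U[t,t^{-1}]$, and set
$$\tU=\bigoplus_{e\in\Z}G_et^e .$$
This is a vertex algebra over $\CC[t]$, and $\tU/t\tU$ is the domain $A=\gr U$. We have
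\begin{equation}\label{rees}
a_n\tU\subset t\tU\quad(a\in\tU,\ n\ge0),\qquad\qquad\bigcap_{k\ge0}t^k\tU=0 .
\end{equation}

Let $\E$ be the algebra of operators on $\tU$ generated by $t$ and the $a_n$ with $a\in\tU$. Give $a_n$ height $0$ if $n<0$ and height $1$ if $n\ge0$, and give $t$ height $2$. Let $\E^d$ be the span of the products of these generators whose heights add up to at least $d$. Then $\E^0=\E$ and $\E^d\E^e\subset\E^{d+e}$. A product of height at least $d$ has at least $d/2$ factors of positive height, so by (\ref{rees}),
\begin{equation}\label{small}
\E^d\,\tU\subset t^{\lceil d/2\rceil}\tU .
\end{equation}

\begin{lem}\label{l2.2}
The algebra $\gr\E=\bigoplus_{d\ge0}\E^d/\E^{d+1}$ is commutative.
\end{lem}

\pf It is generated by the symbols of $t$ and of the $a_n$, and $t$ is central. For $a,b\in\tU$ and $j\ge0$, write $a_jb=tc^j$ with $c^j\in\tU$. The commutator formula gives a finite sum
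$$[a_m,b_n]=t\sum_{j\ge0}\binom mj c^j_{m+n-j},$$
which lies in $\E^2$. This suffices unless $m,n\ge0$. In that case only $j\le m$ contributes, so $m+n-j\ge0$ and the sum lies in $\E^3$.
\qed

\medskip

We may assume that $0\notin\Sigma$. For $\phi\in\Sigma$ put $\tilde\phi=\phi\,t^{\deg\phi}$. Let $\E$ act diagonally on $\prod_{\phi\in\Sigma}\tU$, and set
$$\Phi=(\tilde\phi)_{\phi\in\Sigma},\qquad M^d=\E^d\Phi,\qquad S=\bigoplus_{d\ge0}S_d,\qquad S_d=M^d/M^{d+1}.$$
As a $\gr\E$-module, $S$ is generated by the class of $\Phi$. By Lemma \ref{l2.2}, we may regard it as a commutative graded quotient algebra of $\gr\E$.

For $a\in\tU$, let $\sigma(a)\in S_0$ be the class of $a_{-1}\Phi$, and for $n\ge0$ let $\delta_n(a)\in S_1$ be the class of $a_n\Phi$. These classes vanish when $a\in t\tU$, so $\sigma$ and $\delta_n$ are linear maps on $A$. Since $\Sigma$ is uniformly local, $a_n\Phi=0$ for large $n$. Thus we may define
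$$\delta(a)=\sum_{n\ge0}\delta_n(a)z^{-n-1}\in S_1((z))/S_1[[z]] .$$
For $a\in A$ we also write $a(z)=\sum_{k\ge0}(\partial^{(k)}a)z^k$. The map $a\mapsto a(z)$ is a ring homomorphism from $A$ to $A[[z]]$.

\begin{lem}\label{l2.3}
The map $\sigma$ is a homomorphism of algebras, and $S$ is generated as an $A$-algebra by the class of $t\Phi$ in $S_2$ and the $\delta_n(a)$. Moreover, for $a,b\in A$,
$$\delta(ab)=a(z)\delta(b)+b(z)\delta(a),\qquad \delta(\partial a)=\frac{d}{dz}\delta(a).$$
\end{lem}

\pf Lift $a$ and $b$ to $\tU$. The iterate formula gives
$$(a_{-1}b)_n\Phi=\sum_{k\ge0}\bigl(a_{-1-k}b_{n+k}+b_{n-1-k}a_k\bigr)\Phi ,$$
and the sum is finite. If $n=-1$, every term other than $a_{-1}b_{-1}\Phi$ lies in $M^1$. So $\sigma$ is multiplicative, and clearly $\sigma(1)=1$. The class of $a_{-1-k}\Phi$ is $\sigma(\partial^{(k)}a)$, which proves the assertion about generators.

If $n\ge0$, the terms $b_{n-1-k}a_k\Phi$ with $k<n$ lie in $M^2$. The other terms give
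$$\delta_n(ab)=\sum_{k\ge0}\bigl((\partial^{(k)}a)\,\delta_{n+k}(b)+(\partial^{(k)}b)\,\delta_{n+k}(a)\bigr),$$
which is the first formula. The second follows from $(Ta)_n=-na_{n-1}$.
\qed

\begin{prop}\label{p2.4}
Let $F$ be the field of fractions of $A$. If $\ddim A$ is finite, then $F\otimes_AS$ is a finitely generated $F$-algebra. In particular, it is Noetherian.
\end{prop}

\pf Choose a maximal differentially independent family $s_1,\dots,s_r$ in $A$, and let $A'$ be the differential subalgebra which it generates. Only finitely many of the $\delta_n(s_i)$ are nonzero. Let $Q$ be the quotient of $F\otimes_AS_1$ by their $F$-span, and let
$$\bar\delta:A\longrightarrow Q((z))/Q[[z]]$$
be the map induced by $\delta$. By Lemma \ref{l2.3}, $\bar\delta$ vanishes on $A'$, and it is enough to prove that $\bar\delta=0$.

Let $a\in A$. By maximality there is a nonzero polynomial $p\in A'[X_0,\dots,X_k]$ with $p(a,\partial a,\dots,\partial^ka)=0$. Choose it with $k$ minimal, and then with the least possible degree in $X_k$. Let $q_i\in A$ be the value of $\partial p/\partial X_i$ at $(a,\dots,\partial^ka)$. Our choice ensures that $q_k\ne0$. Applying $\bar\delta$ to the relation, we get
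$$\sum_{i=0}^kq_i(z)\frac{d^i}{dz^i}\bar\delta(a)=0 .$$
Suppose that $\bar\delta(a)\neq0$, and let $yz^{-N}$ be its most singular term, where $N\ge1$ and $0\ne y\in Q$. The coefficient of $z^{-N-k}$ on the left is
$$(-1)^kN(N+1)\cdots(N+k-1)\,q_k\,y .$$
It is not zero, since $Q$ is a vector space over $F$. This contradiction shows that $\bar\delta(a)=0$.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{t2.1}:} Multiply each $x_i$ by a power of $t$ to obtain an operator $\tilde x_i\in\E$. Put
$$N_m=\sum_{i\le m}\E\tilde x_i\Phi,\qquad I_m=\bigoplus_{d\ge0}\bigl((N_m\cap M^d)+M^{d+1}\bigr)/M^{d+1}.$$
The $I_m$ form an ascending chain of homogeneous ideals of $S$. By Proposition \ref{p2.4}, we can fix $m$ so that $F\otimes_AI_i=F\otimes_AI_m$ for all $i>m$.

Let $\mathcal R$ be the set of products, possibly empty, of operators $a_{-1}$ with $a\in\tU\setminus t\tU$. Fix $i>m$. We claim that for each $d\ge0$ there is $f_d\in\mathcal R$ such that
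\begin{equation}\label{approx}
f_d\,\tilde x_i\Phi\in N_m+M^d .
\end{equation}
Take $f_0=1$. Given $f_d$, write $f_d\tilde x_i\Phi=v+w$ with $v\in N_m$ and $w\in M^d$. Then $w\in N_i$, so its class in $S_d$ belongs to $I_i$. Some nonzero element of $A$ multiplies this class into $I_m$. If $a\in\tU$ is a lift of that element, then $a_{-1}w\in N_m+M^{d+1}$, and we take $f_{d+1}=a_{-1}f_d$.

Now let $\phi\in\Sigma$ be annihilated by $x_1,\dots,x_m$. Every element of $N_m$ has $\phi$-component zero. So (\ref{small}) and (\ref{approx}) give $f_d\tilde x_i\tilde\phi\in t^{\lceil d/2\rceil}\tU$. Since $A$ is a domain, each operator in $\mathcal R$ maps $t^k\tU\setminus t^{k+1}\tU$ into itself. Therefore $\tilde x_i\tilde\phi\in t^{\lceil d/2\rceil}\tU$ for every $d$. By (\ref{rees}), $x_i\phi=0$.
\qed

\section{Strong generators of self-dual subalgebras}

Gradings by weight take values in $\frac12\Z_{\ge0}$, and $a_n$ raises weights by $h-n-1$ when $a$ has weight $h$. A set $X$ of homogeneous vectors {\it strongly generates} $U$ if $U$ is spanned by the words $s^1_{-n_1}\cdots s^r_{-n_r}\vac$ with $r\ge0$, $s^i\in X$ and $n_i\ge1$.

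Let $U=\bigoplus_hU_h$ be a M\"obius vertex algebra or superalgebra, with operators $L(-1)=T$, $L(0)$ and $L(1)$. A conformal vector is not required. We say that $U$ is of {\it CFT type} if $U_0=\CC\vac$ and each $U_h$ is finite dimensional, and we put $U_+=\bigoplus_{h>0}U_h$. An even bilinear form on $U$ is {\it invariant} if distinct weight spaces are orthogonal, $L(1)$ is adjoint to $T$, and
\begin{equation}\label{inv}
(a_nu,v)=\epsilon\sum_{k\ge0}\bigl(u,(L(1)^{(k)}a)_{2h-2-n-k}\,v\bigr)\qquad(a\in U_h).
\end{equation}
Here $\epsilon$ is a nonzero scalar which depends only on $h$ and the parities. It is $(-1)^h$ when $a$ is even and $h\in\Z$. We call $U$ {\it self-dual} if it has a nondegenerate invariant form. By [Li1], a vertex operator algebra of CFT type is self-dual if and only if it is simple and $L(1)U_1=0$.

For a purely even graded vertex algebra $W$, let $F^pW$ be the span of the vectors $a^1_{-1-k_1}\cdots a^r_{-1-k_r}\vac$ with $a^i\in W$, $k_i\ge0$ and $\sum k_i\ge p$. We call $W$ {\it integral} if $\gr^FW=\bigoplus_pF^pW/F^{p+1}W$ is a domain (see Proposition \ref{p3.2}). If $W$ is freely generated by finitely many even fields of positive weight, then $\gr^FW$ is the polynomial ring in their derivatives, so $W$ is integral. This includes the Heisenberg and $\beta\gamma$ algebras, the universal affine algebras $V^k(\g)$ and the universal $W$-algebras $W^k(\g,f)$ of simple Lie algebras at every level [KW], and tensor products of these.

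Finally, let $\h$ be a finite dimensional space with a nondegenerate symmetric form $\la\ ,\ \ra$, and let $L\subset\h$ be a finitely generated subgroup on which the form takes integer values. We do not assume that $L$ is definite or that it spans $\h$. The lattice vertex superalgebra
$$V_{\h,L}=\bigoplus_{\mu\in L}M_\h(1)\otimes e^\mu$$
is graded by $L$, and so is $W\otimes V_{\h,L}$. We call $\mu$ the {\it charge}.

\begin{thm}\label{t3.1}
Let $U$ be self-dual and of CFT type, and let $W$ be an integral, strongly finitely generated vertex algebra.

\noindent(i) If $U$ embeds in $W$, then $U$ is strongly finitely generated.

\noindent(ii) If $U$ embeds in $W\otimes V_{\h,L}$ so that each $U_h$ is an $L$-graded subspace, then $U$ is strongly finitely generated.

\noindent(iii) If $U$ is itself integral, then it is strongly finitely generated if and only if there is a constant $c$ with $\sum_{h\le n}\dim U_h\le e^{c\sqrt n}$ for all $n\ge1$.
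\end{thm}

The embeddings in (i) and (ii) need only preserve the vertex operations and the vacuum. They need not preserve the weights or the form.

The next proposition is taken from [Li4].

\begin{prop}\label{p3.2}
Let $W$ be a vertex algebra, $a\in F^pW$ and $b\in F^qW$. Then $Ta\in F^{p+1}W$ and $a_nb\in F^{p+q-n-1}W$ for all $n$, while $a_nb\in F^{p+q-n}W$ for $n\ge0$. The product $a_{-1}b$ and the operator $T$ make $\gr^FW$ a commutative associative algebra with a derivation. As a differential algebra, it is generated by the images in $F^0W/F^1W=W/C_2(W)$ of any set of strong generators.
\end{prop}

\begin{lem}\label{l3.3}
Let $W$ be integral.

\noindent(i) There is a degree function on $W$ with $\gr W\cong\gr^FW$.

\noindent(ii) Let $\mathfrak k=\mathfrak c\oplus\mathfrak d$ be a finite dimensional nondegenerate quadratic space in which $\mathfrak c$ and $\mathfrak d$ are totally isotropic, and let $\Delta$ be a finitely generated subgroup of $\mathfrak c$. If $W$ is strongly finitely generated, then $W\otimes V_{\mathfrak k,\Delta}$ has a degree function whose associated graded algebra has finite differential dimension.
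\end{lem}

\pf (i) The spaces $F^pW$ are graded, and $F^pW\cap W_h=0$ for $p>h$. If $a\in W_h$ lies in $F^pW$ but not in $F^{p+1}W$, put $\deg a=2(h-p)$. The degree of a general vector is the largest degree of its homogeneous components. The assertion now follows from Proposition \ref{p3.2}; the equality in (\ref{deg}) holds because $\gr^FW$ is a domain.

(ii) The form vanishes on $\Delta$, so $\Pi=V_{\mathfrak k,\Delta}$ is purely even and its cocycle may be taken to be trivial. (Such algebras are studied in [BDT].) As a vector space, $\Pi$ is the polynomial ring over $\CC[\Delta]$ in the variables $x(-n)$, where $n\ge1$ and $x$ runs over bases of $\mathfrak c$ and $\mathfrak d$. Grade it by the number of variables from $\mathfrak d$. The operator $T$ is a derivation of this ring, and it preserves the grading since $Te^\alpha=\alpha(-1)e^\alpha$ with $\alpha\in\mathfrak c$.

For $x\in\mathfrak c$ we have $x(0)=0$, and $x(n)$ lowers the degree when $n>0$. For $x\in\mathfrak d$ and $n\ge0$, the operator $x(n)$ preserves the degree. Expanding the normally ordered product which defines $Y(a,z)$, we find for monomials $a$ and $b$ that
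$$Y(a,z)b=(e^{zT}a)\,b+(\text{terms of degree less than }\deg a+\deg b).$$
So we have a degree function on $\Pi$, and $\gr\Pi$ is the polynomial ring above. As a differential algebra it is generated by the $x(-1)$ and the $e^{\pm\alpha}$, for $\alpha$ in a basis of $\Delta$.

On $W\otimes\Pi$ define $\deg\sum w_i\otimes p_i=\max(\deg w_i+\deg p_i)$, where the $p_i$ are distinct monomials. We have $(w\otimes p)_n=\sum_{i+j=n-1}w_i\otimes p_j$, where the subscripts now denote modes. For $n\ge-1$, every term other than $w_{-1}\otimes p_{-1}$ contains a nonnegative mode. Hence the inequalities in (\ref{deg}) hold and the associated graded algebra is $\gr W\otimes\gr\Pi$. This is a polynomial ring over a Laurent polynomial ring over $\gr W$, so it is a domain. It is finitely generated as a differential algebra by Proposition \ref{p3.2}, and so has finite differential dimension.
\qed

\medskip

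For $U$ of CFT type, let $C$ be the sum of $C_2(U)$ and the span of the $a_{-1}b$ with $a,b\in U_+$. The following fact is standard [KL]. We include its proof in order to cover half-integral weights and odd vectors.

\begin{lem}\label{l3.4}
If a set $X\subset U_+$ of homogeneous vectors spans $U_+$ modulo $C$, then $X$ strongly generates $U$.
\end{lem}

\pf Let $U'$ be the span of the words in $X$. Let $h>0$, and suppose that $U'$ contains all vectors of weight less than $h$. The space $C\cap U_h$ is spanned by vectors $a_{-n}b$ with $n\ge1$, where $a$ has positive weight less than $h$. It is therefore enough to show that $a_{-n}b\in U'$ whenever $a$ is a nonempty word, $n\ge1$ and $a_{-n}b$ has weight $h$.

Write $a=s_{-k}a'$ with $s\in X$. By the iterate formula, $a_{-n}b$ is a linear combination of the vectors $s_{-k-j}a'_{j-n}b$ and $a'_{-k-n-j}s_jb$, for $j\ge0$. Those of the first kind lie in $U'$, since $a'_{j-n}b$ has weight less than $h$. Those of the second kind vanish if $a'=\vac$, and otherwise lie in $U'$ by induction on the length of the word.
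\qed

\begin{lem}\label{l3.5}
Suppose that $U$ is self-dual and of CFT type, and is not strongly finitely generated. Then there are weights $0<h_1<h_2<\cdots$ and vectors $u^j,\phi^j\in U_{h_j}$ such that
\begin{equation}\label{dual}
a_n\phi^j=0\quad(a\in U_h,\ n\ge2h),\qquad\qquad u^i_{2h_i-1}\phi^j=\delta_{ij}\vac .
\end{equation}
In the situation of Theorem \ref{t3.1}(ii), we may take $u^j$ and $\phi^j$ to have definite charges $\mu_j$ and $-\mu_j$.
\end{lem}

\pf By Lemma \ref{l3.4}, there are vectors $u^j\in U_{h_j}\setminus C$ of definite parity and increasing weights. Choose $\phi^j\in U_{h_j}$ of the same parity with $(\phi^j,C)=0$ and $(\phi^j,u^j)\ne0$. Apply (\ref{inv}) with $u=\phi^j$. If $n\ge2h$, all the second arguments on the right lie in $C_2(U)$, so $a_n\phi^j=0$. If $n=2h-1$ and $h>0$, we get
$$(a_{2h-1}\phi^j,v)=\epsilon\,(\phi^j,a_{-1}v),$$
which vanishes for $v\in U_+$. Thus $a_{2h-1}\phi^j$ is a multiple of $\vac$, and it is nonzero exactly when $(\phi^j,a)\ne0$. After rescaling $\phi^j$ we have (\ref{dual}).

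In the situation of Theorem \ref{t3.1}(ii), the space $C$ is $L$-graded, so we may choose $u^j$ of a definite charge $\mu_j$. The equations (\ref{dual}) remain true when $\phi^j$ is replaced by its component of charge $-\mu_j$.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{t3.1}:} (i) By Lemma \ref{l3.3}(i) and Proposition \ref{p3.2}, $W$ has a degree function with $\ddim\gr W$ finite. Its restriction to $U$ has the same property. Suppose that $U$ is not strongly finitely generated, and take $u^j$ and $\phi^j$ from Lemma \ref{l3.5}. By (\ref{dual}), the set $\{\phi^1,\phi^2,\dots\}$ is uniformly local. Put $x_i=u^i_{2h_i-1}$. For every $m$, the vector $\phi^{m+1}$ is annihilated by $x_1,\dots,x_m$ but not by $x_{m+1}$. This contradicts Theorem \ref{t2.1}.

(ii) We cancel the form on $L$ with a second lattice algebra, a device familiar from the correspondence between affine $sl_2$ and $N=2$ algebras [FST]. Let $\h^-$ be $\h$ with the negative of its form, and let $V^-=V_{\h^-,L}$. Write $U^\mu$ and $(V^-)^\mu$ for the subspaces of charge $\mu$, and set
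$$\widehat U=\bigoplus_{\mu\in L}U^\mu\otimes(V^-)^\mu .$$
This is a subalgebra of $W\otimes V_{\mathfrak k,\Delta}$, where $\mathfrak k=\h\oplus\h^-$ and $\Delta=\{(\mu,\mu)\mid\mu\in L\}$. The diagonal and the antidiagonal of $\mathfrak k$ are totally isotropic. By Lemma \ref{l3.3}(ii), $\widehat U$ is purely even and has a degree function with $\ddim\gr\widehat U$ finite.

Suppose that $U$ is not strongly finitely generated. Take $u^j$ and $\phi^j$ from Lemma \ref{l3.5}, and put $\lambda_j=-\mu_j$ and $\hat\phi^j=\phi^j\otimes e^{\lambda_j}$. In $V^-$, the series $Y(e^\mu,z)e^\lambda$ begins with $\pm z^{-\la\mu,\lambda\ra}e^{\mu+\lambda}$. More generally, if $b=y^1(-n_1)\cdots y^r(-n_r)e^\mu$ and $\ell=\sum n_i$, then $Y(b,z)e^\lambda\in z^{-\ell-\la\mu,\lambda\ra}V^-[[z]]$. Thus, for $a\in U^\mu$ of weight $h$, (\ref{dual}) gives
\begin{equation}\label{pole}
Y(a\otimes b,z)\hat\phi^j\in z^{-2h-\ell-\la\mu,\lambda_j\ra}\,\widehat U[[z]] .
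\end{equation}

We show that the integers $\la\mu,\lambda_j\ra$ are bounded as $j$ varies, whenever $U^\mu\ne0$. Let $0\ne a\in U^\mu$ have weight $h$, and take $b=e^\mu$. The constant term in (\ref{pole}) is $(a\otimes e^\mu)_{-1}\hat\phi^j$, which is nonzero by (\ref{deg}). So $\la\mu,\lambda_j\ra\ge-2h$ for all $j$. Next choose $v\in U_h$ with $(v,a)\ne0$. Applying (\ref{inv}) to $(v_{-1}\vac,a)$, we see that some mode of a vector of $U$ maps $a$ to $\vac$. Hence $U^{-\mu}\ne0$, and the lower bound for $-\mu$ is an upper bound for $\mu$.

The charges which occur in $U$ generate a subgroup of $L$, and finitely many of them suffice to generate it. On passing to a subsequence of the pairs $(u^j,\phi^j)$, we may therefore assume that $\la\mu,\lambda_j\ra=\kappa(\mu)$ is independent of $j$ for every such charge $\mu$. By (\ref{pole}), the set $\{\hat\phi^1,\hat\phi^2,\dots\}$ is uniformly local in $\widehat U$. Put
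$$x_i=(u^i\otimes e^{\mu_i})_{2h_i-1+\kappa(\mu_i)} .$$
This mode extracts the coefficient of the lowest power of $z$ allowed by (\ref{pole}). Hence
$$x_i\hat\phi^j=\pm\,u^i_{2h_i-1}\phi^j\otimes e^{\mu_i+\lambda_j}=\pm\,\delta_{ij}\,\vac\otimes\vac .$$
As in (i), this contradicts Theorem \ref{t2.1}.

(iii) If $U$ has finitely many strong generators, then by Proposition \ref{p3.2} its graded dimension is bounded by that of the polynomial ring in their derivatives. The required estimate is then the usual one for partitions.

Conversely, assume the estimate. Let $s_1,\dots,s_r\in\gr^FU$ be differentially independent, with all their components of weight at most $h$. For an integer $N\ge\max(2h,1)$, consider the $2^{rN}$ squarefree monomials in the $\partial^ks_i$ with $0\le k<N$. They are linearly independent, and their components have weight at most $r(hN+N^2/2)\le rN^2$. Since $U$ and $\gr^FU$ have the same graded dimension, $2^{rN}\le e^{cN\sqrt r}$. Thus $\ddim\gr^FU\le(c/\log2)^2$. By Lemma \ref{l3.3}(i), $U$ has a degree function with $\ddim\gr U$ finite, and the argument of (i) applies.
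\qed

\begin{cor}\label{c3.6}
Let $W$ be a M\"obius vertex algebra of CFT type which is freely generated by finitely many even fields and has an invariant form with $(\vac,\vac)\ne0$.

\noindent(i) Every simple graded subalgebra of $W$ which is stable under $L(1)$ is strongly finitely generated.

\noindent(ii) Suppose that $W$ is self-dual. Let $\g\subset W_1$ be a simple Lie subalgebra of level $k$ and dual Coxeter number $h^\vee$. If $k+h^\vee\notin\Q_{\le0}$, then the coset
$$U=\{w\in W\mid x_nw=0\text{ for all }x\in\g,\ n\ge0\}$$
is strongly finitely generated.
\end{cor}

\pf (i) The radical of the restricted form is a proper ideal, and so is zero. Apply Theorem \ref{t3.1}(i).

(ii) We have $L(1)W_1=0$, so for $x\in\g$ the adjoint of $x_n$ is $-x_{-n}$, and $[L(1),x_n]=-nx_{n+1}$. Hence $U$ is a graded subalgebra stable under $L(1)$. By Theorem \ref{t3.1}(i), it is enough to show that the form is nondegenerate on $U$.

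Let $H$ be the zero mode of the Sugawara field of $\g$. It preserves each $W_h$ and is self-adjoint, so the form is nondegenerate on its generalized null space $Z$. Clearly $U\subset Z$. Any eigenvector of $H$ can be lowered by positive modes of $\g$ to a nonzero vector which they all annihilate. On such vectors, $H$ acts as the Casimir operator of $\g$ divided by $2(k+h^\vee)$. So every eigenvalue of $H$ has the form
$$\frac{\gamma}{2(k+h^\vee)}+n,\qquad\gamma\in\Q_{\ge0},\quad n\in\Z_{\ge0}.$$
By the hypothesis on $k$, no eigenvalue is a negative integer. Thus the positive modes of $\g$ annihilate $Z$. The Casimir operator is then locally nilpotent on $Z$, so $\g$ acts trivially on it. Therefore $Z=U$.
\qed

\begin{cor}\label{c3.7}
Let $U$ be a vertex operator algebra which satisfies the hypotheses of Theorem \ref{t3.1}(ii). If Zhu's algebra $A(U)$ is finite dimensional, and in particular if $U$ is rational, then $U$ is $C_2$-cofinite.
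\end{cor}

\pf By Theorem 1 of [DGRZ], a simple, strongly finitely generated vertex operator algebra of CFT type is $C_2$-cofinite if and only if its Zhu algebra is finite dimensional. A rational vertex operator algebra has a finite dimensional Zhu algebra by Theorem 8.1 of [DLM].
\qed

\begin{rem}\label{r3.8}{\rm
Self-duality cannot be omitted from Theorem \ref{t3.1}. The polynomials of even degree in $\gamma,T\gamma,T^2\gamma,\dots$ form a commutative subalgebra of the $\beta\gamma$ algebra, and in it the vectors $\gamma\,T^{2j}\gamma$ are linearly independent modulo $C$. Nor can the growth condition in (iii) be replaced by finite generation in the ordinary sense: the algebra $W_{1+\infty}$ of nonintegral central charge is self-dual and finitely generated, and it is freely generated by infinitely many fields [FKRW].

Our proof uses the absence of zero divisors in $\gr U$. It does not decide whether every self-dual subalgebra of CFT type in an arbitrary strongly finitely generated vertex algebra is strongly finitely generated. In particular, it does not cover subalgebras of $V_{\h,L}$ which are not $L$-graded.}
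\end{rem}

\end{document}
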